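\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\pt}{\partial}
\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[Zakharov-Kuznetsov equation in 3D]
{Failure of asymptotic completeness for the Zakharov-Kuznetsov
equation in three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that asymptotic completeness and the strong form of soliton
resolution fail in the energy space for the three dimensional
Zakharov-Kuznetsov equation. We construct arbitrarily small smooth
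solutions which tend to zero uniformly, and most of whose mass is
described neither by solitons nor by a free solution, even after an
arbitrary correction of the phase. This mass forms a beam along the edge
of the radiation cone, where it is trapped for all time by a low
frequency waveguide of finite mass.
\end{abstract}

\maketitle

\section{Introduction}

We study the long time behavior of real valued solutions to the
Zakharov-Kuznetsov equation
\begin{equation}\label{ZK}
\pt_tu+\pt_{x_1}\Delta u=\pt_{x_1}(u^2),\qquad (t,x)\in\R\times\R^3 .
\end{equation}
It was introduced in \cite{ZK} as a model for ion-acoustic waves in a
magnetized plasma, and was justified from the Euler-Poisson system in
\cite{LLS}. The mass and the energy
\[
\int_{\R^3}u^2dx,\qquad
\int_{\R^3}\Big(\frac12|\nabla u|^2+\frac13u^3\Big)dx
\]
are conserved. The scaling $u\mapsto\mu^2u(\mu^3t,\mu x)$ preserves the
equation and the $\dot H^{-1/2}$ norm. The Cauchy problem is globally
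well-posed in $H^k$ for $k>1$ by Molinet-Pilod \cite{MP}, and in $L^2$ and
$H^1$ by Herr-Kinoshita \cite{HK2}.

Two kinds of asymptotic states are known. The first are the solitons
$-Q_c(x_1-ct,x_2,x_3)$, where $c>0$, $Q_c=cQ(\sqrt c\,\cdot)$, and $Q$ is
the ground state of $-\Delta Q+Q=Q^2$. For their orbital and asymptotic
stability see \cite{D,CMPS,FHRY}. The second are the free solutions
$V(t)u_+$, where $V(t)=e^{-t\pt_{x_1}\Delta}$. They propagate in the
radiation cone $\{x_1\le-\sqrt3\,|(x_2,x_3)|\}$. Segata \cite{S3}
constructed a solution of (\ref{ZK}) which scatters to $V(t)u_+$ for
Schwartz functions $u_+$ of any size whose Fourier transform is suitably
small near the plane $\xi_1=0$ and near the cone
\begin{equation}\label{cone}
3\xi_1^2=\xi_2^2+\xi_3^2,
\end{equation}
on which the dispersion degenerates. See \cite{S2} for two dimensions. For
the initial value problem, Herr-Kinoshita \cite{HK1} proved small data
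scattering in critical spaces in dimensions $d\ge5$, and for $d=4$ under a
symmetry assumption.

The basic question is whether these states are complete: is every finite
energy solution of (\ref{ZK}) asymptotic to a sum of solitons and a free
solution? This is the soliton resolution conjecture in its strong form; see
\cite{T} for background. Klein-Roudenko-Stoilov \cite{KRS} conjectured the
resolution for (\ref{ZK}) for sufficiently localized smooth data, and gave
numerical evidence for it.

In this paper we show that the answer in the energy space is negative.
Equation (\ref{ZK}) has a third kind of asymptotic state, which lives on the
cone (\ref{cone}). Let $H^\infty=\bigcap_kH^k$, and let $\mathcal D$ be the
set of real $\phi$ with $\hat\phi\in C_0^\infty(\R^3\setminus\{\xi_1=0\})$.
This set is dense in every real $H^k$.

\begin{thm}\label{main}
Let $M_0>0$, $0<s<1/4$, $\varepsilon>0$, $k_0\in\mathbb N$ and
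$\phi\in\mathcal D$. Then there exist $u_+\in H^\infty$ with
$\|u_+-\phi\|_{H^{k_0}}<\varepsilon$, a function $h(t,x)$ defined for large
$t$, and a global solution $u\in C(\R;H^\infty)$ to (\ref{ZK}), all real
valued, such that for every $k$ and all large $t$,
\begin{equation}\label{asym}
\|u(t)-V(t)u_+-h(t)\|_{H^k}\lesssim_k t^{-1/100}.
\end{equation}
Moreover, the following hold.

\noindent
(i) As $t\to\infty$, we have $\|h(t)\|_{L^2}^2\to M_0$,
$\|h(t)\|_{L^\infty}\lesssim t^{-11/12}$ and $\|u(t)\|_{L^\infty}\to0$.

\noindent
(ii) There is a compact subset $\Sigma$ of
$\{(\rho,\sqrt3\rho,0);\rho\ne0\}$ such that the $L^2$ norm of $\hat h(t)$
outside a $Ct^{-1/4}$-neighborhood of $\Sigma$ tends to zero.

\noindent
(iii) For every $t$, we have $u(t)\in\dot H^{-s}$ and
$\langle x\rangle^{1/300}u(t)\in L^2$.
\end{thm}

By (ii), a fixed amount of mass condenses on a null set of frequencies. No
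free solution and no sum of solitons can do this.

\begin{cor}\label{cor}
Let $k\in\mathbb N$, $0<s<1/4$ and $0<\varepsilon<1$. There is a nonzero
solution $u\in C(\R;H^\infty)$ to (\ref{ZK}) with
$\|u(0)\|_{H^k\cap\dot H^{-s}}<\varepsilon$ and $\|u(t)\|_{L^\infty}\to0$,
such that
\[
\liminf_{t\to\infty}\Big\|u(t)+\sum_jQ_{c_j(t)}(\cdot-z_j(t))
-\mathcal F^{-1}\big[e^{i\Theta(t,\xi)}\hat f\,\big]\Big\|_{L^2}
\ge(1-\varepsilon)\|u(0)\|_{L^2}
\]
for every $f\in L^2$, every real measurable $\Theta$, and every finite or
countable family $c_j(t)>0$, $z_j(t)\in\R^3$ with
$\sup_t\sum_jc_j(t)^{1/2}<\infty$.
\end{cor}

\begin{rem}
Since $\|Q_c\|_{L^2}^2=c^{1/2}\|Q\|_{L^2}^2$, the last condition only says
that the solitons have bounded total mass. Thus resolution fails along every
sequence of times, even if we allow modified scattering and infinitely many
modulated solitons. Small solutions which do not scatter are of course
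known, namely small solitons. The point is that solitons are not the only
obstruction.
\end{rem}

\begin{rem}
The function $h$ is built from an arbitrary smooth amplitude $a$ supported
in a given box, and $u_+$ can be chosen independently of $a$. The choice
$a=0$ gives a solution which scatters to $V(t)u_+$. So an infinite
dimensional family of solutions satisfies
$V(-t)u(t)\rightharpoonup u_+$, and the set of such $u_+$ is dense in every
$H^k$.
\end{rem}

\begin{rem}
Our solutions decay slowly in space. Theorem \ref{main} shows that the
localization hypothesis in the conjecture of \cite{KRS} cannot be dropped.
It does not decide the conjecture for rapidly decaying or generic data, nor
small data scattering in $\dot H^{-1/2}$. It is also compatible with the
weak form of resolution, in which the radiation is only required to vanish
in $L^\infty$.
\end{rem}

\begin{rem}
The idea of a new scattering channel comes from the linear theory. Yafaev
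\cite{Y1,Y2} found such channels for Schr\"odinger operators with
anisotropic or slowly decaying potentials. Ionescu-Jerison \cite{IJ} used
potentials of Knapp type to produce embedded eigenvalues, and Cuenin
\cite{C} showed that faster decay is possible if the Fermi surface has
vanishing curvature. We use both ideas. In our problem, however, the
potential is a part of the solution. It has to evolve by (\ref{ZK}) and to
withstand the reaction of the wave which it traps. On the nonlinear side,
strong soliton resolution was recently disproved for the focusing
mass-critical generalized KdV equation \cite{gKdV}. The mechanism below
depends on the transverse variables, and has no counterpart in one dimension.
\end{rem}

Let us explain the proof. A free wave whose frequency lies on a generator of
(\ref{cone}) travels along the edge of the radiation cone. Over a distance
$t$, it spreads by $t^{1/2}$ in one transverse direction, but only by
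$t^{1/3}$ in the other. A potential of size $t^{-1}$ on a tube of dimensions
$t\times t^{1/3}\times t^{1/2}$ is strong enough to refocus it. The mass of
this potential is
\[
t^{-2}\cdot t\cdot t^{1/3}\cdot t^{1/2}=t^{-1/6},
\]
which is summable over dyadic $t$. Away from (\ref{cone}) the same
computation gives $1$. The $\dot H^{-s}$ norm of the potential is about
$t^{s/3-1/12}$, which explains the condition $s<1/4$. Finally, the potential
has low frequency, so that it hardly moves before the wave arrives.

Accordingly, we take $u_+=\phi+g$, where $g$ is a sum of slightly enlarged
tubes of this kind. We call $g$ the waveguide. With $v=V(t)u_+$, we
construct a beam $h$ which solves the equation linearized at $V(t)g$ to high
accuracy. Then $r=u-v-h$ has to satisfy
\[
\pt_tr+\pt_{x_1}\Delta r=\pt_{x_1}(2vr+2hr+r^2)+E,
\]
where $E$ is the error of $v+h$. There are two difficulties. First,
$\|h(t)\|_{L^\infty}$ is not integrable in time. We overcome this by
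measuring $r$ in a norm which behaves like $\dot H^{-1/2}$ down to
frequencies near $t^{-1/3}$. Every interaction with $h$ is then of low
frequency, or transversal, or non-resonant. Second, the term $vr$ is not a
perturbation on dyadic time intervals, since it is precisely what traps the
beam. We therefore use shorter intervals, and connect them by an energy
estimate in which this term cancels to leading order. The term $r^2$ is
handled by the bilinear estimate of \cite{HK2}.

We write $A\lesssim B$ if $A\le CB$, and $A\sim B$ if
$A\lesssim B\lesssim A$. Constants may depend on all the fixed parameters,
but not on time or on dyadic parameters. The letter $K$ denotes an
arbitrarily large exponent. We write $\tilde u(\sigma,\xi)$ for the
space-time Fourier transform.

Section 2 contains the linear estimates and the function spaces. We construct
the waveguide in Section 3 and the beam in Section 4. The bilinear estimates
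are proved in Section 5, and Theorem \ref{main} and Corollary \ref{cor} in
Section 6. The Appendix contains the computation behind Lemma \ref{conj}.

\section{Linear Dispersive Estimates}

Following Gr\"unrock-Herr \cite{GH}, we put $x=x_1+\sqrt3x_2$,
$y=x_1-\sqrt3x_2$ and $z=2x_3$. We also take $4t$ as the new time and $u/4$
as the new unknown. Then (\ref{ZK}) becomes
\begin{equation}\label{SZK}
\pt_tu+Lu=D(u^2),\qquad D=\pt_x+\pt_y,\quad L=\pt_x^3+\pt_y^3+D\pt_z^2 .
\end{equation}
From now on we work with (\ref{SZK}). We write $\bx=(x,y,z)$,
$\xi=(p,q,\zeta)$ and
\[
V(t)=e^{-tL}=\mathcal F^{-1}e^{it\omega(\xi)}\mathcal F,\qquad
\omega=p^3+q^3+(p+q)\zeta^2 .
\]
The line in Theorem \ref{main} (ii) becomes $q=\zeta=0$.

Let $w=x+y$. We denote by $L_w^\infty L^2$ the $L^\infty$ norm in $w$ of the
$L^2$ norm in $(t,x-y,z)$, and by $L_y^\infty L^2$ the $L^\infty$ norm in
$y$ of the $L^2$ norm in $(t,x,z)$. The spaces $L_w^2L^\infty$ and
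$L^2_yL^\infty$ are defined in the same way.

\begin{lem}\label{lemL}
We have
\begin{align}
&\|V(t)f\|_{L^\infty}\lesssim t^{-7/6}\||D|^{-1/2}f\|_{L^1},\label{decay}\\
&\|\nabla V(t)f\|_{L^\infty_wL^2}
+\|\nabla_{y,z}V(t)f\|_{L^\infty_yL^2}\lesssim\|f\|_{L^2}.\label{smooth}
\end{align}
\end{lem}

\begin{proof}
Estimate (\ref{decay}) is a case of \cite[Lemma 3.3]{LS}; see also
\cite[Lemma 2.1]{S3}. Estimate (\ref{smooth}) is the usual local smoothing
effect \cite{KPV}. For the second term, fix $(p,\zeta)$, change the variable
$q$ to $\omega$, and use Plancherel's theorem together with
$\pt_q\omega=3q^2+\zeta^2$. For the first term, use
$(\pt_p+\pt_q)\omega\sim|\xi|^2$ instead.
\end{proof}

Let $X^{s,b}$ be the space with norm
$\|\langle\xi\rangle^s\langle\sigma-\omega\rangle^b\tilde u\|_{L^2}$.
Herr-Kinoshita \cite[Theorem 3.1]{HK2} proved that for each $s_1>-1/2$ there
are $b\in(1/2,1)$ and $b'\in(b-1,0)$ such that
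\begin{equation}\label{HK}
\|D(u_1u_2)\|_{X^{s_1,b'}}\lesssim\|u_1\|_{X^{s_1,b}}\|u_2\|_{X^{s_1,b}}.
\end{equation}
We fix $s_1=-1/2+10^{-3}$ and the corresponding $b$. Necessarily $b<2/3$. To
see this, take $u_1=u_2=\chi(t)V(t)[N^{3/2}f(N\cdot)]$, where $\hat f$ is
supported near $(1,0,0)$, $\hat\chi\in C_0^\infty$ and $\chi(0)\neq0$. Then
$u_1^2$ has modulation $\sim N^3$ and $L^2$ norm $\gtrsim1$. Letting
$N\to\infty$ in (\ref{HK}) gives $1+3b'\le s_1$.

For an integer $k\ge4$ and $\tau\ge1$, we define
\begin{gather*}
W_\tau(\xi)=(\tau^{-2/3}+|\xi|^2)^{-1/4}\langle\xi\rangle^k,\qquad
\|f\|_{H_\tau}=\|W_\tau\hat f\|_{L^2},\\
\|u\|_X=\tau^{-\frac12}
\|\langle\tau(\sigma-\omega)\rangle^bW_\tau\tilde u\|_{L^2},\qquad
\|F\|_{\mathcal N}=\tau^{\frac12}
\|\langle\tau(\sigma-\omega)\rangle^{b-1}W_\tau\tilde F\|_{L^2}.
\end{gather*}
We denote by $X(I)$ and $\mathcal N(I)$ the restrictions to an interval $I$
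of length $\tau$. Note that $W_\tau$ increases with $\tau$, and that
\begin{equation}\label{triv}
\begin{gathered}
\|f\|_{H^{k-1}}\lesssim\|f\|_{H_\tau}\lesssim\tau^{1/6}\|f\|_{H^k},\qquad
|\xi|W_\tau(\xi)\le|\xi|^{1/2}\langle\xi\rangle^k,\\
\|u\|_{L^2_tH_\tau}\lesssim\tau^{1/2}\|u\|_X,\qquad
\|F\|_{\mathcal N}\lesssim\tau^{1/2}\|F\|_{L^2_tH_\tau}.
\end{gathered}
\end{equation}

\begin{lem}\label{lemX}
Uniformly in $\tau\ge1$ and $t_0\in I$, we have
\begin{align}
&\|u\|_{L^\infty(I;H_\tau)}\lesssim\|u\|_{X(I)}
\lesssim\|u(t_0)\|_{H_\tau}+\|(\pt_t+L)u\|_{\mathcal N(I)},\label{linX}\\
&\|W_\tau\nabla u\|_{L^\infty_wL^2}
+\|W_\tau\nabla_{y,z}u\|_{L^\infty_yL^2}\lesssim\|u\|_X,\label{smoothX}\\
&\|D(u_1u_2)\|_{\mathcal N}\lesssim\tau^{1/1000}\|u_1\|_X\|u_2\|_X,
\label{bilX}
\end{align}
where $W_\tau$ in (\ref{smoothX}) acts as a Fourier multiplier.
\end{lem}

\begin{proof}
Write $u(t,\bx)=\tau^{-2/3}U(t/\tau,\bx/\tau^{1/3})$. Then (\ref{linX})
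becomes the standard linear estimate on a unit interval
\cite[Lemma 2.1]{GTV}. Since $b>1/2$, the function $u$ is a superposition of
waves $e^{i\sigma t}V(t)f_\sigma$ with
$\int\|f_\sigma\|_{H_\tau}d\sigma\lesssim\|u\|_X$. So (\ref{smooth}) implies
(\ref{smoothX}).

By the same scaling, (\ref{HK}) gives (\ref{bilX}) without the power of
$\tau$ when $W_\tau$ is replaced by
$W'=\tau^{1/6}\langle\tau^{1/3}\xi\rangle^{s_1}$. Let $e=10^{-3}$. Since
$\langle\xi_1+\xi_2\rangle\lesssim\langle\xi_1\rangle\langle\xi_2\rangle$
and the norms depend only on $|\tilde u|$, the same holds for the weight
$W'\langle\xi\rangle^{k-e}$. Finally,
$W_\tau\le W'\langle\xi\rangle^{k-e}\le\tau^{e/3}W_\tau$.
\end{proof}

\section{Construction of the Waveguide}

Let $0<\delta\le10^{-5}$, and put
\begin{gather*}
\alpha=\tfrac13-4\delta,\qquad\beta=\tfrac13+3\delta,\qquad
\lambda=1-2\alpha=\tfrac13+8\delta,\qquad\gamma=\tfrac12+\delta,\\
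\nu=\frac{1+\beta+\gamma}2=\frac{11}{12}+2\delta,\qquad
d=\lambda+\frac{2\alpha\lambda}{(\beta-\alpha)(\lambda-\beta)},\qquad
n=\frac32+\frac1{d-\lambda}.
\end{gather*}
We take $\delta$ so small that $\lambda s+17\delta<1/12$. The number $d$ is
chosen so that
\begin{equation}\label{nid}
2(n-1)\alpha\lambda=\alpha\lambda+(\beta-\alpha)(\lambda-\beta)
=\beta(1-\alpha-\beta).
\end{equation}

The part of the beam with frequency $p=\kappa$ will have $y$-frequency $q_c$,
and will be centered at $(-3\kappa^2t,y_c,0)$, where
\[
q_c=\kappa^dt^{-\alpha},\qquad y_c=-\frac3\lambda tq_c^2 .
\]
In the region $x<0$, $t>0$ we use the coordinates
\[
\kappa=\Big(\frac{-x}{3t}\Big)^{1/2},\qquad
Y=\frac{y-y_c(t,\kappa)}{t^\beta},\qquad Z=\frac z{t^\gamma},\qquad
d\bx=6\kappa t^{2\nu}d\kappa\,dY\,dZ .
\]
We fix a box $\mathcal K=[\kappa_-,\kappa_+]\times[-R,R]^2$ with
$0<\kappa_-<\kappa_+$, and let
$B(t)=\{\bx;(\kappa,Y,Z)\in\mathcal K\}$. Since $\beta<\lambda$, on $B(t)$
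and for large $t$ we have
\[
-x\sim t,\qquad -y\sim t^\lambda,\qquad|z|\lesssim t^\gamma .
\]

The map $(t,\kappa)\mapsto(-3\kappa^2t,y_c)$ is a diffeomorphism from
$(0,\infty)^2$ onto the quadrant $x,y<0$. Hence we can define a time
independent potential $G=G_1(x,y)+G_2(x,y)z^2$ for $x,y<0$ by
\begin{equation}\label{G}
G_1(-3\kappa^2t,y_c)=c_1\frac{q_c^3}\kappa,\qquad
G_2(-3\kappa^2t,y_c)=\frac{\gamma(1-\gamma)}{8\kappa^2t^2},\qquad
c_1=\frac{3\alpha}{2n\lambda}.
\end{equation}
Both $G_1$ and $G_2$ are monomials in $|x|$ and $|y|$ with real exponents.
The degree of $G_1$ in $|y|$ is $(3d-1+6\alpha)/(2d-2\lambda)=n$. Replacing
$t$ by $\ell t$, we find
\begin{equation}\label{hom}
G_1(\ell x,\ell^\lambda y)=\ell^{-3\alpha}G_1(x,y),\qquad
G_2(\ell x,\ell^\lambda y)=\ell^{-2}G_2(x,y).
\end{equation}

We cut $G$ into dyadic pieces, whose $y$-frequencies stay away from zero. For
this we use the following fact. If $f_0$ is real and smooth near a compact
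interval $J$, then there is a real Schwartz function which equals $f_0$ on
$J$ and whose Fourier transform vanishes near $0$. Indeed, let
$\chi_J\in C_0^\infty$ be supported where $f_0$ is smooth, with $\chi_J=1$
on $J$. Let $P$ be a smooth even Fourier cutoff to a small neighborhood of
$0$. If the neighborhood is small enough, then $\chi_JP$ is a contraction on
bounded functions supported in $\supp\chi_J$. The solution of
$f=\chi_Jf_0+\chi_JPf$ belongs to $C_0^\infty$, and $f-Pf$ is the required
function.

Take $\psi\in C_0^\infty((-2,-1/2))$ with $\sum_\ell\psi(x/\ell)=1$ for
$x<0$, where $\ell$ runs over dyadic numbers. Let $J\subset(-\infty,0)$ be a
large compact interval and let $R'$ be large. By the fact above, there are
real Schwartz functions $F_1,F_2$ on $\R^3$ with the following properties.
They contain the factor $\psi(x)$. They equal $\psi G_1$ and $\psi G_2z^2$
respectively for $y\in J$, $|z|\le R'$. Their Fourier transforms vanish for
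small $|q|$. We put
\begin{gather*}
G_\ell(\bx)=\ell^{-3\alpha}(F_1+\ell^{-10\delta}F_2)
(x/\ell,y/\ell^\lambda,z/\ell^\gamma),\\
\hat g_\ell(\xi)=\chi(\ell^{1-\delta}p)\chi(\ell^{1/3}q)
\chi(\ell^{1/2}\zeta)\hat G_\ell(\xi),
\end{gather*}
where $\chi\in C_0^\infty((-1,1))$ is even and equals $1$ near $0$. By
(\ref{hom}), for large $t$ and all $\ell$ we have
\begin{equation}\label{GG}
G_\ell=\psi(x/\ell)G\quad\text{in a neighborhood of }B(t).
\end{equation}

In the variables $(x/\ell,y/\ell^\lambda,z/\ell^\gamma)$, the functions
$\ell^{3\alpha}G_\ell$ are bounded in the Schwartz class, and the cutoffs act
only on frequencies $\gtrsim\ell^\delta$. So in these variables
$g_\ell-G_\ell=O(\ell^{-K})$ in the Schwartz class. With
$\Sigma_\ell=[-2\ell,-\ell/2]\times\{0\}^2$, it follows that
\begin{align}
&\supp\hat g_\ell\subset\{|p|\le\ell^{-1+\delta},\
c\ell^{-\lambda}\le|q|\le\ell^{-1/3},\ |\zeta|\le\ell^{-1/2}\},\label{g1}\\
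&\|g_\ell\|_{L^1}\lesssim\ell^{5/6+21\delta},\qquad
\|g_\ell\|_{L^2}\lesssim\ell^{-1/12+17\delta},\label{g2}\\
&|g_\ell(\bx)|\lesssim(\ell+|\bx|)^{-K}\quad\text{if }
\dist(\bx,\Sigma_\ell)\ge\ell/8 .\label{g3}
\end{align}

Let $\ell_0$ be a large dyadic number. We define
\[
g=\sum_{\ell\ge\ell_0}g_\ell,\qquad u_+=\phi+g,\qquad v=V(t)u_+ .
\]
By (\ref{g1}), (\ref{g2}) and the choice of $\delta$, we have
$u_+\in H^\infty\cap\dot H^{-s}$, and $\|g\|_{H^{k_0}}\to0$ as
$\ell_0\to\infty$. It is convenient to regard $\phi$ as the piece with
$\ell=1$. Thus we set $g_1=\phi$ and $v_\ell=V(t)g_\ell$, and sums over
$\ell$ run over $\{1,\ell_0,2\ell_0,4\ell_0,\dots\}$. Every $v_\ell$ has
frequency $\lesssim\ell^{-1/3}$.

\begin{lem}\label{lemv}
Let $t\ge1$ and $\rho_\ell=\ell+t\ell^{-2/3}$. Then
\begin{equation}\label{Al}
\|v_\ell(t)\|_{L^\infty}\lesssim A_\ell(t):=\ell^{30\delta}
\min\{\ell^{-1},(\ell t)^{-1/2},\ell^{1/6}t^{-1},\ell t^{-7/6}\}.
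\end{equation}
For every multi-index $j$, the bound
\begin{equation}\label{tail}
|\pt^jv_\ell(t,\bx)|\lesssim(\ell+|\bx|)^{-K}
\end{equation}
holds if $|\bx|\ge C\rho_\ell$. For $\ell\ge\ell_0$ it holds whenever
$\dist(\bx,\Sigma_\ell)\ge\ell/4+C_0t\ell^{-2/3}$, where $C_0$ is an absolute
constant.
\end{lem}

\begin{proof}
For $\ell=1$ the claims follow from (\ref{decay}) and non-stationary phase.
Let $\ell\ge\ell_0$, and decompose $g_\ell$ into pieces with $|q|\sim\mu$,
where $\mu$ is dyadic and $\ell^{-\lambda}\lesssim\mu\lesssim\ell^{-1/3}$.

Consider the kernel of $V(t)$, localized to $|q|\sim\mu$,
$|p|\lesssim\ell^{-1+\delta}$ and $|\zeta|\lesssim\ell^{-1/2}$. It is bounded
by $\ell^{-3/2+\delta}\mu$. Since $\pt_q^2\omega=6q$, van der Corput's lemma
also bounds it by $\ell^{-3/2+\delta}(t\mu)^{-1/2}$.

Next we enlarge the cutoff in $\zeta$ to $|\zeta|\le\mu/10$. The Hessian of
$\omega$ in $(q,\zeta)$ is definite there, with determinant
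$12q(p+q)-4\zeta^2\sim\mu^2$. After rescaling $(q,\zeta)$ by $\mu$,
stationary phase bounds the kernel by $\ell^{-1+\delta}(t\mu)^{-1}$.

Finally, $|p+q|\sim\mu$ on the piece, so (\ref{decay}) gives the bound
$t^{-7/6}\mu^{-1/2}$. We multiply these four bounds by $\|g_\ell\|_{L^1}$ and
sum in $\mu$. This gives (\ref{Al}).

The kernel of $\pt^jV(t)$, localized to $|\xi|\lesssim\ell^{-1/3}$, is
bounded. For $|\bx|\ge C_0t\ell^{-2/3}/2$ it is
$O(\langle\ell^{-1/3}\bx\rangle^{-K})$ by non-stationary phase. We convolve
it with $g_\ell$. Where
$\dist(\bx',\Sigma_\ell)\le\dist(\bx,\Sigma_\ell)/2$ we use the decay of the
kernel, and elsewhere we use (\ref{g3}). This gives (\ref{tail}).
\end{proof}

We shall need three consequences of (\ref{Al}):
\begin{align}
&\sum_\ell(\ell^{-1/3}+t^{-1/4})A_\ell(t)\lesssim t^{-1-1/40},\label{S1}\\
&\sum_\ell\rho_\ell^{1/2}A_\ell(t)\lesssim t^{-1/2+30\delta},\label{S2}\\
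&\sum_\ell\ell^{-1/4+17\delta}A_\ell(t)\lesssim t^{-1-1/70}.\label{S3}
\end{align}
To check them, first use the last two entries in (\ref{Al}), which cross at
$\ell=t^{1/5}$. They bound $\sum\ell^{-1/3}A_\ell$ by $t^{-1-1/30+6\delta}$,
and the sum in (\ref{S3}) by $t^{-1-1/60+10\delta}$. The middle two entries
cross at $\ell=t^{3/4}$, and give $\sum A_\ell\lesssim t^{-7/8+23\delta}$.
This proves (\ref{S1}) and (\ref{S3}). The first two entries give
$\sum\ell^{1/2}A_\ell\lesssim t^{-1/2+30\delta}$, which with (\ref{S1})
proves (\ref{S2}).

\section{Construction of the Beam}

Let $S^m$ be the class of smooth functions $f$ of
$(t,\kappa,Y,Z)\in[T,\infty)\times\mathcal K$, with $T$ large, such that
$|(t\pt_t)^i\pt_{\kappa,Y,Z}^jf|\lesssim t^m$ for all $i,j$. We write
$\pt_t^*$ for the time derivative at fixed $(\kappa,Y,Z)$. Put $\eta=y-y_c$
and
\begin{gather*}
\Phi=\Phi_0+\Psi,\qquad\Phi_0=-2t\kappa^3,\qquad
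\Psi=\frac{2c_1-2}{1-3\alpha}tq_c^3+q_c\eta+\frac\Gamma2\eta^2
+\frac\Lambda2z^2,\\
\Gamma=-\frac\beta{6q_ct},\qquad\Lambda=-\frac\gamma{2\kappa t}.
\end{gather*}
Here $\Phi_0$ is the phase of the Airy equation:
$\nabla_{t,\bx}\Phi_0=(\kappa^3,\kappa,0,0)$. The following lemma is the
reason for our choice of $G$ and $\Phi$.

\begin{lem}\label{conj}
(i) The operators $e^{-i\Psi}\pt e^{i\Psi}$, where
$\pt\in\{\pt_t,\pt_x,\pt_y,\pt_z\}$, map $S^m$ to $S^{m-\alpha}$.

\noindent
(ii) If $v^\sharp-G\in S^{-1-2\delta}$, then
\[
e^{-i\Phi}\big\{(\pt_t+L)(e^{i\Phi}A)-2D(v^\sharp e^{i\Phi}A)\big\}
=\Big(\pt_t^*+\frac\nu t\Big)A+\mathcal RA,
\]
where $\mathcal R$ is a differential operator which maps $S^m$ to
$S^{m-1-2\delta}$ for every $m$.
\end{lem}

The proof is given in the Appendix. By (i) and the formula for $d\bx$, every
$A\in S^m$ supported in the interior of $\mathcal K$ satisfies
\begin{equation}\label{Hk}
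\|e^{i\Phi}A\|_{H^k}\lesssim t^{m+\nu}.
\end{equation}

\begin{prop}\label{beam}
Let $a$ be a smooth function supported in the interior of $\mathcal K$. There
is $A\in S^{-\nu}$, supported in $\supp a$, with
$A-t^{-\nu}a\in S^{-\nu-2\delta}$, such that
$h=2\,\mathrm{Re}(e^{i\Phi}A)$ satisfies
\begin{equation}\label{res}
\|(\pt_t+L)h-2D((v-v_1)h)\|_{H^k}\lesssim t^{-2},\qquad
\|(v-v_1)h\|_{H^k}\lesssim t^{-1+12\delta}
\end{equation}
for all $k$ and large $t$.
\end{prop}

\begin{proof}
We first describe $v-v_1$ on $B(t)$. Fix an integer $J_0\ge1/\delta$, and put
\[
v^\sharp=\sum_{j<J_0}\frac{(-tL)^jG}{j!}.
\]
Each term is a sum of monomials in $|x|,|y|,z$, and $G\in S^{-3\alpha}$. On
such monomials $\pt_x,\pt_y,\pt_z$ lower the order by $1,\lambda,\gamma$
respectively. So $L$ lowers it by at least $3\lambda=1+24\delta$. Hence
$v^\sharp-G\in S^{-1-12\delta}$. We claim that for every $j$,
\begin{equation}\label{vsharp}
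|\pt_\bx^j(v-v_1-v^\sharp)|\lesssim t^{-2}\quad\text{on }B(t).
\end{equation}

We take $\ell_0$ so large that $C_0\ell_0^{-2/3}\le\kappa_-^2$. Then
(\ref{tail}) applies on $B(t)$ to all $\ell\ge\ell_0$ outside $[t/C,Ct]$, and
these pieces contribute $O(t^{-K})$. For each of the boundedly many remaining
$\ell$, we may replace $g_\ell$ by $G_\ell$, with an error $O(t^{-K})$ in
$H^k$. By Taylor's formula,
\[
\Big\|V(t)G_\ell-\sum_{j<J_0}\frac{(-tL)^jG_\ell}{j!}\Big\|_{H^k}
\le t^{J_0}\|L^{J_0}G_\ell\|_{H^k}\lesssim t^{-24\delta J_0}.
\]
Now (\ref{vsharp}) follows from (\ref{GG}) and Sobolev embedding.

Let $\mathcal R$ be given by Lemma \ref{conj}. At fixed $(\kappa,Y,Z)$, we
define
\[
A^{(0)}=t^{-\nu}a,\qquad
A^{(j+1)}(t)=t^{-\nu}\int_t^\infty(t')^\nu\,\mathcal RA^{(j)}(t')\,dt' .
\]
By induction, $A^{(j)}\in S^{-\nu-2j\delta}$, $A^{(j)}$ is supported in
$\supp a$, and $(\pt_t^*+\nu/t)A^{(j+1)}=-\mathcal RA^{(j)}$. For
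$A=\sum_{j\le J_0}A^{(j)}$ we therefore have
\[
(\pt_t^*+\nu/t+\mathcal R)A=\mathcal RA^{(J_0)}\in S^{-\nu-2}.
\]
Together with (\ref{Hk}) and (\ref{vsharp}), this proves (\ref{res}).
\end{proof}

Since $\int e^{2i\Phi}A^2d\bx\to0$ by integration by parts in $x$, we have
\begin{equation}\label{massh}
\|h(t)\|_{L^2}^2\to12\int\kappa|a|^2d\kappa\,dY\,dZ,\qquad
\|h(t)\|_{L^\infty}\lesssim t^{-\nu}.
\end{equation}

In what follows, $t$ is large and
\[
\tau=\tau(t)=t^{999/1000},\qquad I=[t-\tau,t].
\]
Let $\mathcal C=\{(\kappa^3,\kappa,0,0);\kappa_-\le|\kappa|\le\kappa_+\}$.

\begin{lem}\label{loc}
There are functions $h',h''$ on $\R^4$, with $h=h'+h''$ for times in $I$,
such that the following hold. All Schwartz seminorms of $h''$ are
$O(t^{-K})$. The function $\widetilde{h'}$ is supported within distance
$2t^{-1/4}$ of $\mathcal C$. Moreover,
\begin{equation}\label{hb}
\|h'\|_{L^\infty}\lesssim t^{-11/12},\qquad
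\|h'\|_{L^2_yL^\infty}\lesssim t^{-3/4+2\delta},\qquad
\|h'\|_{L^2_wL^\infty}\lesssim t^{-5/12}.
\end{equation}
\end{lem}

\begin{proof}
Let $h_I$ be the product of $h$ with a cutoff in time, at scale $\tau$, which
equals $1$ on $I$. By Lemma \ref{conj} (i),
$h_I=2\,\mathrm{Re}(e^{i\Phi_0}A')$ with
$|\pt^j_{t,\bx}A'|\lesssim t^{-\alpha|j|}$. Also
$|\pt^j_{t,\bx}\Phi_0|\lesssim t^{1-|j|}$.

Suppose that $(\sigma,\xi)$ has distance $\rho\ge t^{-1/4}$ from
$\mathcal C$. Then each integration by parts in the integral defining
$\tilde h_I(\sigma,\xi)$ gains a factor $(\rho t^\alpha)^{-1}$. Since
$\alpha>1/4$, the function $\tilde h_I$ and all its derivatives are
$O(t^{-K}\langle\rho\rangle^{-K})$ there. We define $h'$ by a smooth Fourier
cutoff of $h_I$ to the $2t^{-1/4}$-neighborhood of $\mathcal C$, and put
$h''=h_I-h'$.

The bounds (\ref{hb}) hold for $h_I$, since it is $O(t^{-\nu})$ and is
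supported in $|y|\lesssim t^\lambda$, $|w|\lesssim t$. Hence they hold for
$h'$.
\end{proof}

\section{Bilinear Dispersive Estimates}

We keep the notation $t,\tau,I$. We first treat the interaction with the
waveguide.

\begin{prop}\label{propv}
We have
\begin{equation}\label{vr}
\tau^{1/2}\|D(vr)\|_{L^2(I;H_\tau)}\lesssim t^{-1/5000}\|r\|_{X(I)}.
\end{equation}
For real $f\in H^\infty$ and $t'\in I$, we have
\begin{equation}\label{comm}
|(D(v(t')f),f)_{H_\tau}|\lesssim t^{-1-1/40}\|f\|_{H_\tau}^2 .
\end{equation}
\end{prop}

\begin{proof}
Fix $\ell$, and let $\mu=C(\ell^{-1/3}+\tau^{-1/3})$ with $C$ large. Then
$v_\ell$ has frequency $\ll\mu$, and
$\mu\lesssim\ell^{-1/3}+t^{-1/4}$. We split $r$ into a part $r_{\rm lo}$ of
frequency $\lesssim\mu$ and dyadic pieces $r_N$ with $N>\mu$.

On frequencies $\lesssim\mu$, both $|\xi|W_\tau$ and $W_\tau^{-1}$ are
$\lesssim\mu^{1/2}$. Hence
\[
\tau^{1/2}\|D(v_\ell r_{\rm lo})\|_{L^2(I;H_\tau)}
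\lesssim\tau\mu A_\ell(t)\|r\|_{X(I)} .
\]
The products $v_\ell r_N$ have frequency $\sim N$, and are almost orthogonal.
By (\ref{smoothX}),
\[
\Big\|\sum_ND(v_\ell r_N)\Big\|_{L^2(I;H_\tau)}
\lesssim\|v_\ell\|_{L^2_wL^\infty}\|r\|_{X(I)},
\]
where the norm of $v_\ell$ is taken over times in $I$. By Lemma \ref{lemv},
this norm is $\lesssim\rho_\ell^{1/2}A_\ell(t)+\rho_\ell^{-K}$. Note that
$\rho_\ell\ge\max\{\ell,t^{3/5}\}$. Summing in $\ell$ by (\ref{S1}) and
(\ref{S2}), we obtain (\ref{vr}) with the constant
\[
t^{-1/40}+\tau^{1/2}t^{-1/2+30\delta}\lesssim t^{-1/5000}.
\]

To prove (\ref{comm}), note that $\mathcal A=W_\tau^2D$ is skew-adjoint on
$L^2$. Therefore
\[
2(D(v_\ell f),f)_{H_\tau}=([\mathcal A,v_\ell]f,f)_{L^2}.
\]
We split $\mathcal A=\mathcal A_{\rm lo}+\sum_{N>\mu}\mathcal A_N$ as above.
The symbol of $\mathcal A_{\rm lo}$ is bounded, and its term involves only
frequencies $\lesssim\mu$ of $f$. So it contributes
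$O(\mu A_\ell\|f\|_{H_\tau}^2)$. The term with $\mathcal A_N$ involves only
frequencies $\sim N$ of $f$. The kernel $k_N$ of $\mathcal A_N$ satisfies
$\||\bx|k_N\|_{L^1}\lesssim W_\tau(N)^2$, where $W_\tau(N)$ denotes the value
at $|\xi|=N$. Thus
\[
\|[\mathcal A_N,v_\ell]\|_{L^2\to L^2}
\lesssim W_\tau(N)^2\|\nabla v_\ell\|_{L^\infty}
\lesssim W_\tau(N)^2\mu A_\ell .
\]
Summing in $N$, and then in $\ell$ by (\ref{S1}), we obtain (\ref{comm}).
\end{proof}

The next estimate is the key to the stability of the beam. H\"older's
inequality alone would lose the factor $t\|h\|_{L^\infty}\approx t^{1/12}$.

\begin{prop}\label{proph}
We have $\|D(hr)\|_{\mathcal N(I)}\lesssim t^{-1/60}\|r\|_{X(I)}$.
\end{prop}

\begin{proof}
We extend $r$ to $\R^4$ with comparable norm, and use Lemma \ref{loc}. The
contribution of $h''$ is negligible by (\ref{bilX}).

Let $\xi$ be the frequency of $r$, and $\xi'$ that of $h'r$. Since
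$|\xi-\xi'|\lesssim1$, by almost orthogonality we may assume that
$\langle\xi\rangle\sim\langle\xi'\rangle\sim N$ for a dyadic $N\ge1$. We
normalize $\|r\|_X=1$, and put $\epsilon=t^{-1/5}\ge\tau^{-1/3}$. We have
\begin{equation}\label{wt}
\begin{aligned}
|\xi'|W_\tau(\xi')&\lesssim N^{k+1/2}\min\{1,|\xi'|^{1/2}\},\\
W_\tau(\xi)^{-1}&\lesssim N^{1/2-k}\min\{1,(|\xi|+\epsilon)^{1/2}\}.
\end{aligned}
\end{equation}
We apply Fourier projections to $r$ and to $h'r$, and distinguish three
cases. Below, $C_1$ is a large constant.

\vskip1mm\noindent
{\it Case 1: $\min\{|\xi|,|\xi'|\}\le C_1\epsilon$.} Then $N\sim1$. By
(\ref{triv}), (\ref{wt}) and (\ref{hb}), the contribution is
\[
\lesssim\tau\epsilon^{1/2}\|h'\|_{L^\infty}
\lesssim t^{1-1/10-11/12}=t^{-1/60}.
\]

\noindent
{\it Case 2: $|(q,\zeta)|\ge\epsilon N$.} The wave $r$ crosses the beam in
the $y$ direction. By (\ref{smoothX}), (\ref{wt}) and (\ref{hb}), the
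contribution is
\[
\lesssim\tau^{1/2}N\|h'\|_{L^2_yL^\infty}(\epsilon N)^{-1}
\lesssim t^{-1/20+2\delta}.
\]

\noindent
{\it Case 3: $|(q,\zeta)|<\epsilon N$ and $|\xi|,|\xi'|>C_1\epsilon$.} The
space-time frequency of $h'$ is
\[
(\sigma_h,\xi'-\xi)=(\kappa^3,\kappa,0,0)+O(t^{-1/4}),\qquad
\kappa_-\le|\kappa|\le\kappa_+ .
\]
Hence the resonance function is
\[
\Omega:=\omega(\xi')-\omega(\xi)-\sigma_h
=3\kappa p(p+\kappa)+\kappa\zeta^2+O(t^{-1/4}N^2).
\]
If $N$ is larger than a suitable constant, then
$|p|\sim|p+\kappa|\sim N$. For the remaining $N$, we have
$|p|,|p+\kappa|\ge\epsilon$ provided that $C_1$ is large, and one of these
two numbers is at least $\kappa_-/2$. Since $\zeta^2\le\epsilon^2N^2$ and
$t^{-1/4}\ll\epsilon$, in both situations $|\Omega|\gtrsim\epsilon N^2$.
Therefore either $r$ or $h'r$ has modulation $\gtrsim\epsilon N^2$.

If $r$ has such a modulation, the contribution is
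\[
\lesssim\tau N\|h'\|_{L^\infty}(\tau\epsilon N^2)^{-b}
\lesssim t^{1/12}(\tau\epsilon)^{-1/2}.
\]
Otherwise the $\mathcal N$ norm gains the factor
$(\tau\epsilon)^{b-1}\le(\tau\epsilon)^{-1/3}$. It remains to bound
$\tau^{1/2}\|D(h'r)\|_{L^2_tH_\tau}$. For $N\sim1$ this is
$\lesssim\tau\|h'\|_{L^\infty}$. For $N\gg1$ it is
$\lesssim\tau^{1/2}\|h'\|_{L^2_wL^\infty}$ by (\ref{smoothX}). Both bounds
are $O(t^{1/12})$. Since $\tau\epsilon\ge t^{3/4}$, Case 3 contributes
$O(t^{-1/6})$.
\end{proof}

\begin{lem}\label{lemE}
The error $E=D((v+h)^2)-(\pt_t+L)h$ satisfies
$\|E\|_{\mathcal N(I)}\lesssim t^{-1/70}$.
\end{lem}

\begin{proof}
We write
\[
E=D(v^2)+D(h^2)+2D(v_1h)+\{2D((v-v_1)h)-(\pt_t+L)h\}.
\]
For $\ell\le\ell'$, the product $v_\ell v_{\ell'}$ has frequency
$\lesssim\ell^{-1/3}$. So by (\ref{triv}), (\ref{g2}) and (\ref{S3}), at each
time in $I$,
\[
\|D(v^2)\|_{H_\tau}
\lesssim\sum_\ell\ell^{-1/6}A_\ell\sum_{\ell'\ge\ell}\|g_{\ell'}\|_{L^2}
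\lesssim t^{-1-1/70}.
\]
Next, $\|D(v_1h)\|_{H_\tau}\lesssim t^{-7/6}$ by (\ref{decay}) and
(\ref{Hk}). The term in braces is $O(\tau^{1/6}t^{-2})$ in $H_\tau$ by
(\ref{res}). These three terms are acceptable by (\ref{triv}).

Finally, Lemma \ref{loc} shows that $h$ has negligible frequencies below
$\kappa_-/2$. Hence $\|h(t)\|_{H_\tau}\lesssim1$. By (\ref{res}), we have
$\|(\pt_t+L)h\|_{\mathcal N(I)}\lesssim\tau t^{-1+12\delta}\le1$. Thus
$\|h\|_{X(I)}\lesssim1$ by (\ref{linX}), and Proposition \ref{proph} gives
$\|D(h^2)\|_{\mathcal N(I)}\lesssim t^{-1/60}$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $u\in C(\R;H^\infty)$ be a real solution to (\ref{SZK}). Then $r=u-v-h$
satisfies
\begin{equation}\label{req}
(\pt_t+L)r=2D(vr)+F,\qquad F=2D(hr)+D(r^2)+E .
\end{equation}
The following lemma carries a bound for $r$ one step backward in time.

\begin{lem}\label{step}
For each $k\ge4$ there is $T_k$, independent of $u$, with the following
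property. If $t\ge T_k$ and $\|r(t)\|_{H_\tau}\le t^{-1/100}$, then
\[
\|r\|_{L^\infty(I;H_\tau)}\lesssim t^{-1/100},\qquad
\|r(t-\tau)\|_{H_\tau}\le(t-\tau)^{-1/100}.
\]
\end{lem}

\begin{proof}
Consider the Duhamel map of (\ref{req}) with the data $r(t)$. By Lemma
\ref{lemX}, (\ref{vr}), Proposition \ref{proph} and Lemma \ref{lemE}, it
sends a function of $X(I)$ norm $\rho$ to one of norm
\[
\lesssim t^{-1/100}+t^{-1/5000}\rho+t^{1/1000}\rho^2 .
\]
The corresponding bound holds for differences. So for large $t$ the map is a
contraction on a ball of radius $Ct^{-1/100}$. Solutions to (\ref{SZK}) are
unique in $L^\infty(I;H^3)$ by the usual $L^2$ estimate for the difference.
Hence the fixed point is $r$, and
\[
\|r\|_{X(I)}\lesssim t^{-1/100},\qquad
\|F\|_{\mathcal N(I)}\lesssim t^{-1/70}+t^{1/1000-1/50}\lesssim t^{-1/70}.
\]
This gives the first claim.

For the second claim we must not lose a constant factor. We write
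$r=r_1+r_2$, where $(\pt_t+L)r_2=F$ and $r_2(t)=0$. Then
$\|r_2\|_{X(I)}\lesssim t^{-1/70}$ by (\ref{linX}), and
\[
(\pt_t+L)r_1=2D(vr_1)+2D(vr_2),\qquad r_1(t)=r(t).
\]
By (\ref{vr}), we have $\|D(vr_2)\|_{L^1(I;H_\tau)}\lesssim t^{-1/70}$. Since
$L$ is skew-adjoint on $H_\tau$, estimate (\ref{comm}) and Gronwall's
inequality yield
\[
\|r_1(t-\tau)\|_{H_\tau}
\le(1+Ct^{-1/40})\big(\|r(t)\|_{H_\tau}+Ct^{-1/70}\big).
\]
Thus $\|r(t-\tau)\|_{H_\tau}\le t^{-1/100}+Ct^{-1/70}$. On the other hand,
\[
(t-\tau)^{-1/100}-t^{-1/100}\ge\tfrac1{100}t^{-11/1000},
\]
and $11/1000<1/70$. This proves the second claim for large $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We choose $\ell_0$ so large that $g$ has $H^{k_0}$ norm less than
$\varepsilon$ in the original variables. By (\ref{massh}), we can choose $a$
so that the mass of $h$ in the original variables tends to $M_0$.

For a large integer $j$, let $u_j\in C(\R;H^\infty)$ be the solution to
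(\ref{SZK}) with $u_j(j)=v(j)+h(j)$. It exists by \cite{MP}. Starting from
$t=j$, we apply Lemma \ref{step} repeatedly, replacing $t$ by $t-\tau(t)$ at
each step. This is allowed because $W_\tau$ decreases when $\tau$ decreases.
We obtain
\begin{equation}\label{final}
\|u_j(t)-v(t)-h(t)\|_{H_{\tau(t)}}\lesssim_kt^{-1/100},\qquad
T_k\le t\le j,
\end{equation}
uniformly in $j$.

In particular, $u_j$ is bounded in $H^3$ and $\pt_tu_j$ is bounded in $L^2$
on $[T_4,j]$. By the Arzel\`a-Ascoli theorem, a subsequence converges in
$H^2_{\rm loc}$, locally uniformly in $t\ge T_4$. The limit
$u\in L^\infty(T_4,\infty;H^3)$ solves (\ref{SZK}). By weak lower
semicontinuity, it satisfies (\ref{final}) for every $k$ and all large $t$.
By uniqueness and \cite{MP}, it extends to a solution in $C(\R;H^\infty)$.
Now (\ref{triv}) gives (\ref{asym}).

Assertion (i) follows from (\ref{massh}), (\ref{asym}) and
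$\|v(t)\|_{L^\infty}\lesssim\sum A_\ell(t)\to0$. Assertion (ii) follows from
Lemma \ref{loc}.

It remains to prove (iii) at a fixed time $t_0$. Let $P_\mu$ be the
projection to $|\xi|\le\mu$, with $\mu$ small, and take $t=\mu^{-2}$. By
(\ref{final}) and Lemma \ref{loc},
\[
\|P_\mu(u-v)(t)\|_{L^2}\lesssim(\mu+\tau^{-1/3})^{1/2}\lesssim\mu^{1/4}.
\]
By Bernstein's inequality and the conservation of mass,
$\|P_\mu D(u^2)\|_{L^2}\lesssim\mu^{5/2}$. Duhamel's formula between $t_0$
and $t$ then gives $\|P_\mu(u-v)(t_0)\|_{L^2}\lesssim\mu^{1/4}$. Since
$s<1/4$ and $u_+\in\dot H^{-s}$, we conclude that $u(t_0)\in\dot H^{-s}$.

Finally, let $\rho$ be large and $t=\rho^{1/2}$. The conservation laws bound
$u$ in $H^1$. So the local mass identity gives
\[
\int_{|\bx|\ge2\rho}u(t_0)^2d\bx
\le\int_{|\bx|\ge\rho}u(t)^2d\bx+C\frac t\rho .
\]
On $|\bx|\ge\rho$ the function $h(t)$ vanishes. The $L^2$ norm of $v(t)$
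there is $O(\rho^{-1/13})$, by (\ref{tail}) for $\ell\ll\rho$ and by
(\ref{g2}) for $\ell\gtrsim\rho$. In view of (\ref{asym}), the right hand
side is $O(\rho^{-1/100})$. Summing over dyadic $\rho$, we obtain
$\langle\bx\rangle^{1/300}u(t_0)\in L^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We return to the original variables, and apply Theorem \ref{main} with
$\phi=0$ and $M_0=1$. Then $\|u(0)\|_{L^2}\le1+\varepsilon$. Let $\Omega_t$
be the neighborhood of $\Sigma$ in (ii). It stays away from the origin, and
its measure tends to zero. Hence the $L^2(\Omega_t)$ norm of any fixed $L^2$
function tends to zero. This applies to $\hat u_+$ and to $\hat f$, and it is
not affected by phase factors. By (\ref{asym}), (i) and (ii), we get
$\|\hat u(t)\|_{L^2(\Omega_t)}\to1$.

Moreover, $|\hat Q_c(\xi)|=c^{-1/2}|\hat Q(\xi/\sqrt c)|\lesssim
c^{1/2}|\xi|^{-2}$. So the Fourier transform of the sum of solitons is
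uniformly bounded on $\Omega_t$, and its $L^2(\Omega_t)$ norm tends to zero.
The lower limit in the statement is therefore at least
$1\ge(1-\varepsilon)\|u(0)\|_{L^2}$.

This conclusion is invariant under the scaling $u\mapsto\mu^2u(\mu^3t,\mu x)$.
As $\mu\to0$, the norm of the rescaled data in $H^k\cap\dot H^{-s}$ tends to
zero. This completes the proof.
\end{proof}

\appendix
\section{Proof of Lemma \ref{conj}}

We say that an operator has order $m'$ if it maps $S^m$ to $S^{m+m'}$ for
every $m$. Let $\mathcal T=\pt_t-3\kappa^2\pt_x$. Since
$\mathcal T\kappa=0$, this is the time derivative at fixed $(\kappa,y,z)$.
Using $\pt_ty_c=-3q_c^2$ at fixed $\kappa$, we find
\begin{gather*}
\pt_y=t^{-\beta}\pt_Y,\qquad\pt_z=t^{-\gamma}\pt_Z,\qquad
\pt_x=-\frac1{6\kappa t}\big(\pt_\kappa-(\pt_\kappa y_c)\pt_y\big),\\
\mathcal T=\pt_t^*+3q_c^2\pt_y-\frac\beta tY\pt_Y-\frac\gamma tZ\pt_Z .
\end{gather*}
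Thus $\pt_x$, $\mathcal T$ and $\pt_t$ have order $-1+5\delta$. Also
\[
\Psi\in S^{12\delta},\qquad\Psi_y=q_c+\Gamma\eta\in S^{-\alpha},\qquad
\Gamma\eta\in S^{-1/3-\delta},\qquad\Psi_z=\Lambda z\in S^{\gamma-1}.
\]
Hence, after conjugation by $e^{i\Psi}$, the operators $\pt_t$ and $\pt_x$
have order $-1+17\delta$, $\pt_y$ has order $-\alpha$, and $\pt_z$ has order
$-1/2+\delta$. This proves (i).

We turn to (ii), and first conjugate by $e^{i\Phi_0}$. Since
$\nabla_{t,\bx}\Phi_0=(\kappa^3,\kappa,0,0)$ and $-3\kappa\kappa_x=1/(2t)$,
the operator $\pt_t+L-2D(v^\sharp\,\cdot)$ becomes
$\mathcal P+\mathcal P'$, where
\begin{align*}
\mathcal P&=\mathcal T+\frac1{2t}+\pt_y^3+i\kappa\pt_z^2-2i\kappa G,\\
\mathcal P'&=3i\kappa\pt_x^2+3i\kappa_x\pt_x+i\kappa_{xx}+\pt_x^3+D\pt_z^2
-2D(v^\sharp\,\cdot)-2i\kappa(v^\sharp-G).
\end{align*}
Recall that $v^\sharp\in S^{-3\alpha}$. By the orders just computed, every
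term of $e^{-i\Psi}\mathcal P'e^{i\Psi}$ except the last has order at most
$-4/3+16\delta$. The last has order $-1-2\delta$ by assumption.

Since $\Psi_{yy}=\Gamma$, $\Psi_{zz}=\Lambda$ and $\Psi_{yyy}=0$, we have
$e^{-i\Psi}\mathcal Pe^{i\Psi}=i\mathcal E+\mathcal P_1+\mathcal P_2$ with
\begin{align*}
\mathcal E&=\mathcal T\Psi-\Psi_y^3-\kappa\Psi_z^2-2\kappa G,\\
\mathcal P_1&=\mathcal T+\frac1{2t}-3\Psi_y^2\pt_y-3\Psi_y\Gamma
-2\kappa\Psi_z\pt_z-\kappa\Lambda,\\
\mathcal P_2&=3i\Psi_y\pt_y^2+3i\Gamma\pt_y+\pt_y^3+i\kappa\pt_z^2 .
\end{align*}
The four terms of $\mathcal P_2$ have orders $-1-2\delta$, $-1-7\delta$,
$-1-9\delta$ and $-1-2\delta$. Since $-6q_c\Gamma=\beta/t$ and
$-2\kappa\Lambda=\gamma/t$, we have
\[
\mathcal P_1=\pt_t^*+\frac{1+\beta+\gamma}{2t}
-3\Gamma^2\eta^2\pt_y-3\Gamma^2\eta,
\]
and the last two terms have order $-1-5\delta$.

It remains to show that $\mathcal E\in S^{-1-2\delta}$. We have
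$G_1(x,y)=c_1\kappa^{-1}q_c^3(1+\eta/y_c)^n$ and $\eta/y_c\in S^{-5\delta}$.
So replacing $G_1$ by its second order Taylor polynomial in $\eta$ causes an
error in $S^{-3\alpha-15\delta}=S^{-1-3\delta}$. Replacing $G_2(x,y)z^2$ by
$G_2(x,y_c)z^2$ causes an error in $S^{2\gamma-2-5\delta}=S^{-1-3\delta}$.
The term $\Gamma^3\eta^3$ in $\Psi_y^3$ also belongs to $S^{-1-3\delta}$.

What is left of $\mathcal E$ is a linear combination of $1$, $\eta$,
$\eta^2$ and $z^2$. We use $\mathcal T\eta=3q_c^2$, (\ref{G}) and
$y_c=-3tq_c^2/\lambda$, and denote by a prime the time derivative at fixed
$\kappa$. The four coefficients are
\begin{align*}
1:&\quad(2c_1-2)q_c^3+3q_c^3-q_c^3-2c_1q_c^3=0,\\
\eta:&\quad q_c'-\frac{2nc_1q_c^3}{y_c}
=-\frac{\alpha q_c}t+\frac{2nc_1\lambda q_c}{3t}=0,\\
\eta^2:&\quad\frac{\Gamma'}2-3q_c\Gamma^2-\frac{n(n-1)c_1q_c^3}{y_c^2}
=\frac{\beta(1-\alpha)-\beta^2-2(n-1)\alpha\lambda}{12q_ct^2}=0,\\
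z^2:&\quad\frac{\Lambda'}2-\kappa\Lambda^2
-\frac{\gamma(1-\gamma)}{4\kappa t^2}
=\frac{\gamma-\gamma^2-\gamma(1-\gamma)}{4\kappa t^2}=0,
\end{align*}
where we used (\ref{nid}) in the third line. Hence
$\mathcal E\in S^{-1-3\delta}$, and (ii) follows. \qed

\begin{thebibliography}{99}

\bibitem{CMPS} C\^ote R., Mu\~noz C., Pilod D. and Simpson G.,
\textit{Asymptotic stability of high-dimensional Zakharov-Kuznetsov
solitons}, Arch. Ration. Mech. Anal. {\bf 220} (2016), 639--710.

\bibitem{C} Cuenin J.-C., \textit{Embedded eigenvalues of generalized
Schr\"odinger operators}, J. Spectr. Theory {\bf 10} (2020);
arXiv:1709.06989.

\bibitem{D} de Bouard A., \textit{Stability and instability of some nonlinear
dispersive solitary waves in higher dimension}, Proc. Roy. Soc. Edinburgh
Sect. A {\bf 126} (1996), 89--112.

\bibitem{gKdV} \textit{Failure of strong soliton resolution for the focusing
mass-critical gKdV equation}, preprint, arXiv:2612.47839.

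\bibitem{FHRY} Farah L. G., Holmer J., Roudenko S. and Yang K.,
\textit{Asymptotic stability of solitary waves of the 3D quadratic
Zakharov-Kuznetsov equation}, Amer. J. Math. {\bf 145} (2023), 1695--1775.

\bibitem{GTV} Ginibre J., Tsutsumi Y. and Velo G., \textit{On the Cauchy
problem for the Zakharov system}, J. Funct. Anal. {\bf 151} (1997), 384--436.

\bibitem{GH} Gr\"unrock A. and Herr S., \textit{The Fourier restriction norm
method for the Zakharov-Kuznetsov equation}, Discrete Contin. Dyn. Syst.
{\bf 34} (2014), 2061--2068.

\bibitem{HK1} Herr S. and Kinoshita S., \textit{The Zakharov-Kuznetsov
equation in high dimensions: small initial data of critical regularity},
J. Evol. Equ. {\bf 21} (2021), 2105--2121.

\bibitem{HK2} Herr S. and Kinoshita S., \textit{Subcritical well-posedness
results for the Zakharov-Kuznetsov equation in dimension three and higher},
Ann. Inst. Fourier (Grenoble) {\bf 73} (2023), 1203--1267; arXiv:2001.09047.

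\bibitem{IJ} Ionescu A. D. and Jerison D., \textit{On the absence of positive
eigenvalues of Schr\"odinger operators with rough potentials}, Geom. Funct.
Anal. {\bf 13} (2003), 1029--1081.

\bibitem{KPV} Kenig C. E., Ponce G. and Vega L., \textit{Oscillatory
integrals and regularity of dispersive equations}, Indiana Univ. Math. J.
{\bf 40} (1991), 33--69.

\bibitem{KRS} Klein C., Roudenko S. and Stoilov N., \textit{Numerical study
of soliton stability, resolution and interactions in the 3D
Zakharov-Kuznetsov equation}, Phys. D {\bf 423} (2021), 132913.

\bibitem{LLS} Lannes D., Linares F. and Saut J.-C., \textit{The Cauchy
problem for the Euler-Poisson system and derivation of the
Zakharov-Kuznetsov equation}, Progr. Nonlinear Differential Equations Appl.
{\bf 84} (2013), 181--213.

\bibitem{LS} Linares F. and Saut J.-C., \textit{The Cauchy problem for the 3D
Zakharov-Kuznetsov equation}, Discrete Contin. Dyn. Syst. {\bf 24} (2009),
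547--565.

\bibitem{MP} Molinet L. and Pilod D., \textit{Bilinear Strichartz estimates
for the Zakharov-Kuznetsov equation and applications}, Ann. Inst. H.
Poincar\'e C Anal. Non Lin\'eaire {\bf 32} (2015), 347--371.

\bibitem{S2} Segata J., \textit{Existence of wave operators for
Zakharov-Kuznetsov equation in two space dimensions}, Discrete Contin. Dyn.
Syst. {\bf 51} (2026), 230--249.

\bibitem{S3} Segata J., \textit{Scattering problem for Zakharov-Kuznetsov
equation in three space dimensions}, preprint, arXiv:2603.01338.

\bibitem{T} Tao T., \textit{Why are solitons stable?}, Bull. Amer. Math. Soc.
{\bf 46} (2009), 1--33.

\bibitem{Y1} Yafaev D. R., \textit{On the break-down of completeness of wave
operators in potential scattering}, Comm. Math. Phys. {\bf 65} (1979),
167--179.

\bibitem{Y2} Yafaev D. R., \textit{New scattering channels in a two-body
system with slowly decreasing interaction}, St. Petersburg Math. J. {\bf 8}
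(1997), 165--182.

\bibitem{ZK} Zakharov V. E. and Kuznetsov E. A., \textit{Three-dimensional
solitons}, Sov. Phys. JETP {\bf 39} (1974), 285--286.

\end{thebibliography}
\end{document}
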